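# An isomorphism theorem for nonsingular Bernoulli shifts: Fisher information replaces entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Sinai and Ornstein theorems for shifts of product measures that have no absolutely continuous invariant probability. Under the Doeblin condition, every such shift splits off an iid process of infinite entropy. Under a growth condition, it is isomorphic to a nonsingular Gaussian shift. For marginals $p+v_n/\sqrt{|n|}$, with $(v_n)$ of bounded variation, we give a complete isomorphism classification away from one critical value. The shifts with marginals $p+v\,1_{n>0}/\sqrt n$, $v\ne0$, are conservative exactly when the Fisher information $I=\sum_i v(i)^2/p(i)$ is at most $2$. In that range $I$ is a complete invariant, whatever the alphabet and whatever the entropy of $p$.

## 1. Introduction

A *system* is an invertible nonsingular transformation of a standard probability space. Factor maps and isomorphisms ($\cong$) are equivariant and preserve measure classes. We write $\mathsf B$ for the iid shift on $[0,1]^{\mathbb Z}$.

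Let $A$ be a finite set with $|A|\ge2$, and let $\rho=\bigotimes_{n\in\mathbb Z}\rho_n$ be a product measure on $A^{\mathbb Z}$. We assume throughout that
$$\inf_{n,i}\rho_n(i)>0,\qquad \sum_n|\rho_{n+1}-\rho_n|^2<\infty .$$
The first condition is the Doeblin condition. The second says that the left shift $T$ is nonsingular. We denote this system by $X_\rho$.

If $\sum_n|\rho_n-p|^2<\infty$ for some $p$, then $\rho\sim p^{\mathbb Z}$, and the entropy $H(p)$ classifies $X_\rho$ by Ornstein's theorem [O]. Otherwise we call $\rho$ *nonstationary*.

### Previous results

Conservative nonstationary shifts were found by Krengel [Kr] and Hamachi [Ha]. Their ergodicity and Krieger type, and hence their orbit equivalence classes, are now well understood [Ko, DL, VW, BKV, BV]. Much less is known about factors and isomorphism.

Kosloff and Soo proved that $X_\rho$ always has an iid factor [KS1]. If $\rho_n\to p$, they obtained finitary iid factors of entropy arbitrarily close to $H(p)$ [KS2]. Here *finitary* means almost everywhere continuous. They left open whether a finitary factor of entropy $H(p)$ must exist, and whether a conservative shift can have an iid factor of larger entropy.

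The standard test case is the binary family of Vaes and Wahl [VW]:
$$\rho_n(0)=\tfrac12+\frac c{\sqrt n}\ \text{ for large } n>0,\qquad \rho_n(0)=\tfrac12\ \text{ otherwise}. \tag{1}$$
It is conservative below, and dissipative above, an undetermined constant $c^*>1/6$. The ergodic index distinguishes countably many of its members [KS1, Theorem 3]. To my knowledge, no analogue of Ornstein's theorem was known for conservative nonstationary shifts.

### New results

**Theorem 1 (absorption).** *If $\rho$ is nonstationary, then $X_\rho\cong X_\rho\times\mathsf B$. Every iid process on a finite or countable alphabet is a finitary factor of $X_\rho$.*

This answers both questions of Kosloff and Soo. It also shows that the upper bound $H(p)$ for finitary factors, stated in [KS2, Theorem 1.4], fails without a further hypothesis. Remark 6 locates the gap.

Put $D(r)=\sum_n|\rho_{n+r}-\rho_n|^2$. Call $\rho$ *tame* if $D(r)=O(|r|^\beta)$ for some $\beta\in(0,1/6)$. Conservativity already forces $D(r)=O(\log r)$ along a subsequence, by (4) below. A tame $\rho$ has a limiting marginal $p$ (Lemma 8). Define the Fisher norm and the *amplitude* by
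$$\|v\|_p^2=\sum_{i\in A}\frac{|v(i)|^2}{p(i)},\qquad 
\Phi_\rho(\theta)=\frac{\big\|\sum_n(\rho_{n+1}-\rho_n)e^{-in\theta}\big\|_p}{|e^{i\theta}-1|}.$$

**Theorem 2 (isomorphism).** *Let $\rho,\rho'$ be tame and nonstationary, on any finite alphabets.*

1. *$X_\rho$ is isomorphic to the Gaussian shift $G(a)$ of Section 3 with means $a_n=\big((\rho_n(i)-p(i))/\sqrt{p(i)}\big)_{i\in A}$.*
2. *If $\Phi_\rho-\Phi_{\rho'}\in L^2(-\pi,\pi)$, then $X_\rho\cong X_{\rho'}$.*
3. *$X_\rho$ is isomorphic to its inverse and embeds in a nonsingular flow. For every positive probability vector $p'$ with at least two entries, $X_\rho$ is isomorphic to a shift with limiting marginal $p'$.*

Call $\rho$ *regular* if, for $n\neq0$,
$$\rho_n=p+\frac{v_n}{\sqrt{|n|}}+\varepsilon_n,\qquad \sum_n|v_{n+1}-v_n|<\infty,\qquad \sum_n|\varepsilon_n|^2<\infty .$$
For such $\rho$ and $n\ge1$ put
$$d_n=\big(\|\rho_n-p\|_p^2+\|\rho_{-n}-p\|_p^2\big)^{1/2},\qquad 
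I(\rho)=\|v_{+\infty}\|_p^2+\|v_{-\infty}\|_p^2=\lim_{N\to\infty}\frac{\sum_{n\le N}d_n^2}{\log N}.$$

**Theorem 3 (classification).** *Let $\rho,\rho'$ be regular and nonstationary, on any finite alphabets.*

1. *$X_\rho$ is conservative if $I(\rho)<2$, and totally dissipative if $I(\rho)>2$.*
2. *If $\sum_n(d_n-d_n')^2<\infty$, then $X_\rho\cong X_{\rho'}$.*
3. *Conversely, if $I(\rho)<2$ and $X_\rho\cong X_{\rho'}$, then $\sum_n(d_n-d'_n)^2<\infty$.*

All totally dissipative shifts are isomorphic, so this classifies the regular shifts with $I\neq2$.

**Corollary 4.** *Consider regular $\rho$ for which $v_n$ is constant on each half-line and $I=I(\rho)>0$. The isomorphism class of $X_\rho$ depends only on $I$. Call it $X_I$.*

1. *$X_I$ is conservative if and only if $I\le2$. In particular, (1) is conservative if and only if $c\le1/\sqrt2$.*
2. *$X_I\times X_J\cong X_{I+J}$, and every nonzero power of $X_I$ is isomorphic to $X_I$.*
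3. *$X_J$ is a factor of $X_I$ if and only if $J\le I$ or $I>2$.*
4. *$X_I\cong X_J$ if and only if $I=J$ or both exceed $2$.*

I do not classify the shifts that are not regular, or the general regular shift with $I=2$.

The main construction, in Section 4, replaces symbols by stopped Brownian paths, as in Skorokhod's embedding. It then splices these paths into one white noise using a critical last-in-first-out queue. The queue is a continuous form of Meshalkin's matching [Me, HP]. Theorem 2(1) may be viewed as an exact, equivariant counterpart of asymptotic equivalence to white noise in statistics [N]. A related universality result for multiplicative chaos is [KK].

### Standard facts

For a system $(X,\mu,T)$, put $\omega_r=d(\mu\circ T^r)/d\mu$. We abbreviate "absolutely continuous invariant probability" to *a.c.i.p.*

* **(Kakutani)** Two product measures with equivalent marginals are equivalent if the squared Hellinger distances of the marginals are summable. Otherwise they are singular.
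* **(Hopf)** The conservative part of a system is $\{\sum_r\omega_r=\infty\}$ [A]. All totally dissipative systems on nonatomic spaces are isomorphic, and they have every system as a factor [KS2, Proposition 2.1 and Theorem 1.1].
* **(Hajian–Kakutani [HK])** A system with no a.c.i.p. is, modulo null sets, a countable union of weakly wandering sets. These are sets with infinitely many pairwise disjoint translates.
* **(Berendschot–Vaes)** Suppose that the shift of a nonatomic product measure $\bigotimes\mu_n$, on a standard base space, is nonsingular, and that $\mu_n$ converges in total variation to a measure equivalent to $\mu_0$. Then the shift is either totally dissipative, or conservative and ergodic. This is [BV, Theorem A], since the convergence forces the set $C_0$ there to be conull.
* **(Burkholder [Bu])** For a martingale with $L^1$ norm at most $2$, the square function and every transform by predictable multipliers bounded by $1$ exceed $t$ in modulus with probability at most $C/t$.

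We write $(Sf)_n=f_{n+1}$, $\nabla=S-1$ and $\hat f(\theta)=\sum_n f_ne^{-in\theta}$. Constants $c,C>0$ may change from line to line.

## 2. Absorption

**Lemma 5.** *If $\rho$ is nonstationary, then $X_\rho$ has no a.c.i.p.*

*Proof.* Suppose that $m=h\rho$ is an invariant probability. Approximating $h$ by functions of finitely many coordinates gives
$$m(F)=m(T^{-n}F)=\rho(T^{-n}F)+o(1)\qquad(|n|\to\infty)$$
for each cylinder $F$. Hence $\rho_n$ converges to some $p$, and $m=p^{\mathbb Z}$. By Kakutani's theorem, $\sum|\rho_n-p|^2<\infty$. ∎

### Proof of Theorem 1

**Step 1: free bits.** We use a variant of the bit extraction in [KS1]. Fix symbols $0,1\in A$ and consider the words $001011$ and $000111$. Their nonempty proper prefixes have more zeros than ones, and their nonempty proper suffixes have more ones than zeros. Thus no two occurrences overlap. Exchanging one word for the other, at any set of occurrences, neither creates nor destroys an occurrence.

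Given $x\in A^{\mathbb Z}$, replace every occurrence by $00{*}{*}11$ and call the result $y$. These sequences form a subshift $Y$ without isolated points. Let $\nu$ be the law of $y$; almost every $y$ is aperiodic. Let $E\subset Y$ be the clopen set where $00{*}{*}11$ starts at $0$. Then $x$ is equivalent to $y$ together with one bit for each $n$ with $T^ny\in E$.

Given $y$ and all the other bits, the odds for the bit at $n$ are
$$\rho_{n+2}(1)\rho_{n+3}(0):\rho_{n+2}(0)\rho_{n+3}(1).$$
So the bits are independent given $y$, with biases $O(|\rho_{n+3}-\rho_{n+2}|)$. By Kakutani's theorem we may make them fair without changing the measure class.

An a.c.i.p. for $Y$ would therefore lift to one for $X_\rho$, so $Y$ has none. Also, by the Doeblin condition and the law of large numbers, almost every forward orbit visits each nonempty clopen subset of $Y$ with positive lower density.

**Step 2: compression.** *For each nonempty clopen $F\subset Y$ and $\epsilon>0$, there are a clopen $K$ with $\nu(K)>1-\epsilon$ and a continuous $r:K\to\mathbb Z$ such that $y\mapsto T^{r(y)}y$ injects $K$ into $F$.*

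For a Borel set $U$ and $y\in U$, let $r_U(y)$ be the least $r\ge0$ such that
$$\sum_{i=0}^r(1_U-1_F)(T^iy)=0 .$$
Where $r_U$ is finite, $T^{r_U(y)}y\in F$. This map is injective. Indeed, if $y$ and $T^ky$, with $0<k\le r$, were both sent to $T^ry$, then the sum over $[0,k-1]$ would vanish, contradicting minimality.

By the Hajian–Kakutani theorem, some finite union $V$ of weakly wandering sets has $\nu(V)>1-\epsilon$. Orbits visit $V$ with density zero, so $r_V<\infty$ almost everywhere on $V$. Choose $R$ with $\nu\{y\in V:r_V(y)\le R\}>1-\epsilon$. By nonsingularity, the same inequality holds for a clopen set $U$ close enough to $V$ in measure. Take $K=\{y\in U:r_U(y)\le R\}$.

**Step 3: back and forth.** Consider injections $(y,k)\mapsto T^{r(y,k)}y$, with $r$ continuous, from a compact open subset of $Y\times\mathbb N$ onto a proper clopen subset of $E$. Such a map can be extended, within this class, in two ways.

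* Given $k$, choose a nonempty proper clopen subset $F$ of the unused part of $E$. Use Step 2 to make the domain cover all but $\epsilon$ of $Y\times\{k\}$.
* Choose a proper clopen subset $F$ of the unused part of $E$ that contains all but $\epsilon$ of its measure. For a new index $k$, send $(y,k)$ to $y$ for $y\in F$.

Start from the empty map and alternate these moves, letting $\epsilon\to0$ and treating each $k$ infinitely often. The result is a bijection between open conull subsets of $Y\times\mathbb N$ and of $E$. Thus, for almost every $y$, the map $(n,k)\mapsto n+r(T^ny,k)$ is a bijection from $\mathbb Z\times\mathbb N$ onto the positions of the bits.

Let $z_{n,k}$ be the bit at that position. Then $x\mapsto(y,z)$ is an isomorphism from $X_\rho$ to $Y\times\mathsf B$. Since $\mathsf B\cong\mathsf B\times\mathsf B$, we get $X_\rho\cong X_\rho\times\mathsf B$.

Each $z_{n,k}$ is a finitary function of $x$. Any countably supported law can be sampled by reading an almost surely finite number of the bits $z_{n,1},z_{n,2},\dots$. This gives the finitary factors. ∎

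**Remark 6.** It follows that $p^{\mathbb Z}$ is a finitary factor of every nonsingular finite-alphabet Bernoulli shift with limiting marginal $p$, even without the Doeblin condition. As in [KS2], merge the $p$-null symbols into a symbol of positive mass. The resulting measure is either equivalent to $p^{\mathbb Z}$ or covered by Theorem 1.

The upper bound claimed in [KS2, Theorem 1.4] rests on Lemma 4.2 there. A finitary code is determined on a countable union of cylinders of full $\rho$-measure. That lemma infers that finitely many of these cylinders nearly exhaust the limiting measure $p^{\mathbb Z}$. But $p^{\mathbb Z}$ is singular to a nonstationary $\rho$, so the union need not have full $p^{\mathbb Z}$-measure. The inference is valid if the coding radii at the sites $n\in\mathbb Z$ form a tight family.

## 3. Gaussian shifts

Let $a:\mathbb Z\to\ell^2(\mathbb N)$ be real, with $\sum_n|\nabla a_n|^2<\infty$. Let $G(a)$ be the shift in $n$ of independent normal variables $x_{n,L}$, $(n,L)\in\mathbb Z\times\mathbb N$, with means $a_n(L)$ and variance $1$. Finite vectors are padded with zeros. Thus
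$$G(a)\times\mathsf B\cong G(a\oplus0),\qquad G(a)\times G(b)\cong G(a\oplus b).$$
Put $\hat a=\widehat{\nabla a}/(e^{i\theta}-1)$ and $\Phi_a=|\hat a|$. This is an even function.

The next lemma is an instance of the affine Gaussian functor of [AIM]. In particular it gives $G(a)\times\mathsf B\cong G(a)$.

**Lemma 7.** *If $\Phi_a-\Phi_b\in L^2$, then $G(a)\cong G(b)$. Every $G(a)$ embeds in a nonsingular flow.*

*Proof.* In terms of the white noise $\xi=x-a$, the transformation is $\xi\mapsto S\xi+\nabla a$. Orthogonal operators of $\ell^2(\mathbb Z\times\mathbb N)$ act on white noise and preserve its law. Translations by $\ell^2$ vectors preserve its measure class.

For $0<\theta<\pi$, choose measurably a unitary $U(\theta)$ with
$$|U(\theta)\hat a(\theta)-\hat b(\theta)|=|\Phi_a(\theta)-\Phi_b(\theta)|,$$
and put $U(-\theta)=\overline{U(\theta)}$. This Fourier multiplier is a real orthogonal operator $U$ commuting with $S$. It satisfies $U\nabla a=\nabla b+\nabla z$, where $\hat z=U\hat a-\hat b\in L^2$. Hence $\xi\mapsto U\xi+z$ is an isomorphism.

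For the flow, let $S^t$ be the multiplier $e^{it\theta}$ on $(-\pi,\pi)$, and define $c_t\in\ell^2$ by $\hat c_t=(e^{it\theta}-1)\hat a$. The maps $\xi\mapsto S^t\xi+c_t$ form a continuous nonsingular action of $\mathbb R$ with time-one map $G(a)$. ∎

## 4. Tame shifts are Gaussian

In this section $\rho$ is tame.

### 4.1 Three lemmas

Let $\mathcal A_R=R^{-1}(1+S+\dots+S^{R-1})$. For $R=2^j$, $j\ge0$, put
$$g_j=(\mathcal A_R-\mathcal A_{2R})\rho=\tfrac12\mathcal A_R(\rho-S^R\rho).$$

**Lemma 8.** *We have*
$$\|g_j\|_2^2\le CR^{\beta},\quad\|\nabla g_j\|_2^2\le CR^{\beta-2},\quad\|g_j\|_\infty^2\le CR^{\beta-1},\quad\|g_j\|_3^2\le CR^{\beta-1/3}. \tag{2}$$
*There is a probability vector $p$ such that $\delta:=\rho-p=\sum_jg_j\in\ell^3$.*

*Proof.* The first bound is tameness. The second follows from $\nabla\mathcal A_R=(S^R-1)/R$, the third from Cauchy–Schwarz, and the fourth from $\|g\|_3^3\le\|g\|_\infty\|g\|_2^2$. So $\sum g_j$ converges in $\ell^3$. The remainder $\rho-\sum g_j=\lim_j\mathcal A_{2^j}\rho$ is constant, because $\|\nabla\mathcal A_R\rho\|_2=D(R)^{1/2}/R\to0$. ∎

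The queue will need the following condition:
$$\liminf_{N\to\infty}\frac1{\sqrt N}\Big|\sum_{0\le n<N}\delta_n\Big|<\infty
\quad\text{and}\quad
\liminf_{N\to\infty}\frac1{\sqrt N}\Big|\sum_{-N\le n<0}\delta_n\Big|<\infty. \tag{3}$$

**Lemma 9.** *If (3) fails, then $X_\rho$ and $G(\delta/\sqrt p)$ are totally dissipative.*

*Proof.* For both systems, the product formula for Hellinger integrals gives
$$\mathbb E\sqrt{\omega_r}\le e^{-D(r)/8}. \tag{4}$$
It suffices to show that the right side is summable. By reflection we may assume that $s_j=2^{-j/2}\sum_{0\le n<2^j}\delta_n$ satisfies $|s_j|\to\infty$.

The functions $2^{-(k+1)/2}(1_{[0,2^k)}-1_{[2^k,2^{k+1})})$, $k\ge0$, are orthonormal. The corresponding coefficients of $S^r\delta$ are $\alpha_k(r)=2^{(k+1)/2}g_k(r)$. By Lemma 8,
$$s_j=\sum_{k\ge j}2^{(j-k-1)/2}\alpha_k(0),\qquad|\alpha_k(0)|\le C2^{\beta k/2},\qquad\sum_r|\alpha_k(r)|^2\le C4^k.$$
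The terms with $k>2j$ contribute $O(1)$ to $s_j$. Put $\Xi_J=\sum_{k\le J}|\alpha_k(0)|^2$. Young's inequality gives $\sum_{j\le J}|s_j|^2\le C(J+\Xi_{2J})$. Hence $\Xi_J/J\to\infty$.

All but $O(4^J)$ integers $r$ satisfy $\sum_{k\le J}|\alpha_k(r)|^2\le1$. For these $r$, Bessel's inequality gives $D(r)^{1/2}\ge\Xi_J^{1/2}-1$. Thus $\#\{r:D(r)\le t\}\le e^{o(t)}$, and the sum converges. ∎

The next bound is a standard use of Harris's inequality; compare [DSW].

**Lemma 10.** *Let $\xi_i$ be independent and centred, with variances bounded below and $\sup_i\mathbb Ee^{c|\xi_i|}<\infty$. Put $M_l=\xi_1+\dots+\xi_l$. For $x\ge0$ and $r\ge2$,*
$$\mathbb P(M_l\ge-x\text{ for all }l\le r)\le C\,\frac{x+\log r}{\sqrt r}.$$

*Proof.* Let $F$ be this event. Optional stopping at the first passage below $-x$ gives
$$\mathbb E[(x+M_r)^+1_F]\le x+\mathbb E\max_{i\le r}|\xi_i|\le x+C\log r.$$
Both $1_F$ and $(x+M_r)^+$ are increasing in the $\xi_i$. By Harris's inequality, the left side is at least $\mathbb P(F)\,\mathbb EM_r^+$. The second and fourth moments of $M_r$ give $\mathbb EM_r^+\ge c\sqrt r$. ∎

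### 4.2 Trading a symbol for white noise

Fix symbols $0,1\in A$. Let $\bar\rho,\bar p,\bar\delta$ be obtained by merging them into one symbol $*$. If $|A|=2$, then $X_{\bar\rho}$ is a point. Put
$$\lambda=p(0)+p(1),\quad q=\frac{p(1)}\lambda,\quad \ell=\frac1{\sqrt{\lambda q(1-q)}},\quad a_n=\ell\big((1-q)\delta_n(1)-q\,\delta_n(0)\big).$$
A direct calculation gives the following identity of quadratic forms in $\delta_n$:
$$\|\delta_n\|_p^2=\|\bar\delta_n\|_{\bar p}^2+a_n^2. \tag{5}$$

**Proposition 11.** *If (3) holds, then $X_\rho\times\mathsf B\cong X_{\bar\rho}\times G(a)$.*

*Proof.* **Step 1: symbols become stopped paths.** Let $\mathcal J=(-q\ell,(1-q)\ell)$. Let $P$ be the law of Brownian motion started at $0$ and stopped on leaving $\mathcal J$. Write $\tau$ for the exit time and $\zeta$ for the exit point. Then $P(\zeta>0)=q$ and $\mathbb E_P\tau=1/\lambda$.

Let $\lambda_n=\rho_n(0)+\rho_n(1)$. Take $y$ with law $\bar\rho$, and take independent standard Brownian motions $w^n$, $n\in\mathbb Z$. Put $X^n_s=w^n_s+a_ns$. Let $\tau_n$ be the exit time of $X^n$ from $\mathcal J$ if $y_n=*$, and let $\tau_n=0$ otherwise. Let $\mathsf Z$ be the shift of the independent sequence $(y_n,X^n|_{[0,\tau_n]})$. We claim that
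$$X_\rho\times\mathsf B\cong \mathsf Z\times\mathsf B. \tag{6}$$

At each site with $x_n\in\{0,1\}$, split the uniform variable into two independent uniform variables, and keep one of them. Convert the other, by a fixed isomorphism of probability spaces, into a path with law $P(\cdot\mid\zeta>0)$ if $x_n=1$, or $P(\cdot\mid\zeta<0)$ if $x_n=0$. This coding is invertible.

Given $y_n=*$, the resulting path has $P$-density $1+(\lambda/\lambda_n)a_n\zeta$, which is bounded below by the Doeblin condition. The path in $\mathsf Z$ has $P$-density $\exp(a_n\zeta-a_n^2\tau/2)$. These densities differ by $O(|\delta_n|^2(1+\tau))$. Since $\sum|\delta_n|^4<\infty$, Kakutani's theorem proves (6).

**Step 2: the queue.** The $\tau_n$ are independent. They have a uniformly bounded exponential moment and variances bounded below. The mean exit time is a smooth function of the drift, so
$$\mathbb E\tau_n=1+(\text{a fixed linear function of }\delta_n)+O(|\delta_n|^2). \tag{7}$$
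Let $H:\mathbb R\to\mathbb R$ be right-continuous, with $H(0-)=0$, slope $-1$, and a jump $\tau_n$ at each integer $n$.

By Hölder's inequality, $\sum_{|n|\le N}|\delta_n|^2=O(N^{1/3})$. So (3) and (7) show that $\mathbb EH(N-)=O(\sqrt{|N|})$ along a sequence $N\to+\infty$, and along a sequence $N\to-\infty$. Along these sequences, the central limit theorem gives $\mathbb P(H(N-)<-\sqrt{|N|})\ge c$ eventually. By Kolmogorov's zero-one law, almost surely
$$\liminf_{t\to+\infty}H(t)=\liminf_{t\to-\infty}H(t)=-\infty. \tag{8}$$

We work on this shift-invariant event. Think of a job of length $\tau_n$ arriving at time $n$. Define
$$t_n(s)=\inf\{t\ge n:H(t)<H(n)-s\}\quad(s\ge0),\qquad n(t)=\max\{n\le t:H(n-)<H(t)\}.$$
Both are finite by (8). Note that *the function $t_n$ depends only on $(\tau_k)_{k>n}$*.

The map $(n,s)\mapsto t_n(s)$ is a bijection from $\bigsqcup_n\{n\}\times[0,\tau_n)$ onto $\mathbb R$. Indeed, if $n=n(t)$, then $H\ge H(t)$ on $[n,t]$. So $t=t_n(s)$ with $s=H(n)-H(t)\in[0,\tau_n)$. Conversely, let $t=t_n(s)$ with $s<\tau_n$. As $H$ has no downward jumps, $H(t)=H(n)-s$ and
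$$H(n-)<H(t)\le H(k-)\qquad(n<k\le t). \tag{9}$$
Hence $n=n(t)$.

On $[0,\tau_n)$, the map $t_n$ consists of finitely many translations. So the bijection preserves Lebesgue measure. By (8), each bounded time interval meets only finitely many jobs. By (9), the job $n(t)$ served at time $t$ is the most recent unfinished one.

Splice the paths together. For a step function $f$ of bounded support, put
$$W(f)=\sum_n\int_0^{\tau_n}f(t_n(s))\,dX^n_s .$$
This is a finite sum of increments, and it defines the increments of a continuous path $W$.

The map $\Psi:\mathsf Z\to(y,W)$ is Borel and equivariant. It is also injective. To recover the $n$th path, start at time $n$ and give the increments of $W$ to the most recently arrived job whose path has not yet left $\mathcal J$. The arrivals are read from $y$, and job $n$ finishes in finite time.

**Step 3: the drifts almost agree.** Put $b_n(s)=(a_{\lfloor t_n(s)\rfloor}-a_n)1_{s<\tau_n}$. We show that
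$$\mathcal C:=\sum_n\int_0^\infty b_n(s)^2\,ds\quad\text{has finite mean}. \tag{10}$$
Let $\kappa(n,m)$ be the expected time spent on job $n$ during $[m,m+1)$. Put
$$\mathcal E(f)=\sum_{n\le m}\kappa(n,m)|f_m-f_n|^2 .$$
Then $\mathbb E\,\mathcal C=\mathcal E(a)\le C\mathcal E(\delta)$. Also $\sum_m\kappa(n,m)=\mathbb E\tau_n\le C$.

Let $r\ge3$, and suppose that job $n$ is served at a time $t\in[m,m+1)$, where $m\ge n+r$. By (9), and since $H(t)\ge H((m+1)-)$,
$$\sum_{i=n}^{n+l-1}(\tau_i-1)>0\quad\text{and}\quad\sum_{i=m-l+1}^{m}(\tau_i-1)\le0\qquad(1\le l\le r).$$
Call these two events $F_n^+$ and $F_m^-$. Put
$$\epsilon_r(n)=r^{-1/2}\Big(\log r+\sum_{|k-n|\le r}|\delta_k|\Big).$$
By (7), $|\mathbb E\tau_k-1|\le C|\delta_k|$. Apply Lemma 10, conditioning first on $\tau_n$ in the case of $F_n^+$. This gives
$$\sum_{m\ge n+r}\kappa(n,m)\le\mathbb E[\tau_n1_{F_n^+}]\le C\epsilon_r(n),\qquad
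\sum_{n\le m-r}\kappa(n,m)\le\mathbb P(F_m^-)\le C\epsilon_r(m).$$

Split $\mathcal E(f)$ according to whether $m-n<r$. Cauchy–Schwarz bounds the short-range part, and the last display bounds the long-range part. Using Hölder's inequality and $\delta\in\ell^3$, we obtain
$$\begin{aligned}\mathcal E(f)&\le Cr^2\|\nabla f\|_2^2+C\sum_n|f_n|^2\epsilon_r(n)\\
&\le C\Big(r^2\|\nabla f\|_2^2+\frac{\log r}{\sqrt r}\|f\|_2^2+\sqrt r\,\|f\|_3^2\Big).\end{aligned}$$
Take $f=g_j$ and $r=\lceil3\cdot2^{j/3}\rceil$. By (2), $\mathcal E(g_j)\le C(j+1)2^{(\beta-1/6)j}$. Since $\beta<1/6$, Minkowski's inequality gives $\mathcal E(\delta)^{1/2}\le\sum_j\mathcal E(g_j)^{1/2}<\infty$. This proves (10).

**Step 4: absolute continuity.** Let $Q$ be the law of $(y,W)$ under which $y$ has law $\bar\rho$ and $W$ is an independent white noise with drift $a_{\lfloor t\rfloor}$. We show that $\Psi_*\mathbb P\ll Q$.

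Let $\mathcal G^n_s$ be generated by $y$, by all $w^k$ with $k>n$, and by $w^n|_{[0,s]}$. The function $t_n$ is $\mathcal G_0^n$-measurable. Suppose that $h_n$ is a complex process, progressively measurable for $(\mathcal G^n_s)$, and that $\sum_n\int|h_n|^2$ is bounded by a constant. Then
$$\mathbb E\Big[\exp\sum_n\Big(\int h_n\,dw^n-\frac12\int h_n^2\,ds\Big)\,\Big|\,y\Big]=1. \tag{11}$$
For a finite range of $n$, integrate out the smallest index first. Its factor has conditional mean $1$ given $\mathcal G_0^n$, and the other factors are $\mathcal G^n_0$-measurable. The finite products are bounded in $L^2$ and converge in probability, which gives (11) in general.

For $K>0$, truncate the drift by setting
$$b_n^K(s)=b_n(s)\,1\Big\{\sum_{k>n}\int_0^\infty b_k^2+\int_0^sb_n^2<K\Big\}.$$
Then $\sum_n\int(b_n^K)^2\le K$. With $h_n=b_n^K$, the exponential in (11) is the density of a probability $\mathbb P^K\sim\mathbb P$, under which $y$ still has law $\bar\rho$. Put
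$$W^K(f)=\sum_n\int_0^{\tau_n}f(t_n(s))\,\big(dw^n_s-b_n^K(s)\,ds\big).$$
Apply (11) with $h_n(s)=b_n^K(s)+if(t_n(s))1_{s<\tau_n}$. Since $\sum_n\int_0^{\tau_n}f(t_n(s))^2ds=\int f^2$, we get
$$\mathbb E^K\big[e^{iW^K(f)}\mid y\big]=e^{-\frac12\int f^2}.$$
So under $\mathbb P^K$, the process $W^K$ is a white noise independent of $y$.

On $\{\mathcal C<K\}$ we have $W(f)=W^K(f)+\int f(t)a_{\lfloor t\rfloor}dt$. Hence every $Q$-null set has $\Psi_*\mathbb P$-measure at most $\mathbb P(\mathcal C\ge K)$. This tends to $0$ by (10).

**Step 5: conclusion.** The measure $Q$ is a product over unit time intervals, and its marginals converge as required by the Berendschot–Vaes theorem.

If $Q$ is ergodic, then the invariant set $\{d\Psi_*\mathbb P/dQ>0\}$ is conull, so $\Psi$ is an isomorphism. If $Q$ is totally dissipative, then so is $\mathsf Z$, and the two are isomorphic by Hopf's theorem.

Finally, expand $W$ on each unit interval in an orthonormal basis beginning with the constant $1$. This identifies the shift of $Q$ with $X_{\bar\rho}\times G(a)$. Now use (6) and $G(a)\times\mathsf B\cong G(a)$. ∎

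### 4.3 Proof of Theorem 2

We first show that $X_\rho\times\mathsf B\cong G(\delta/\sqrt p)$. If (3) fails, this follows from Lemma 9 and Hopf's theorem.

Suppose that (3) holds. Tameness and (3) pass to $\bar\rho$, so we can apply Proposition 11 repeatedly until one symbol is left. We obtain $X_\rho\times\mathsf B\cong G(\mathcal L\delta)$ for a linear map $\mathcal L$. By (5), $\mathcal L$ is an isometry for $\|\cdot\|_p$ on vectors of sum zero. Both $\mathcal L\delta$ and $\delta/\sqrt p$ therefore have amplitude $\Phi_\rho$, and Lemma 7 applies.

Theorem 1 removes the factor $\mathsf B$, which proves part 1. Part 2 and the flow follow from Lemma 7. The inverse of $X_\rho$ is isomorphic to the shift with marginals $\rho_{-n}$, which has the same amplitude.

For the last assertion, define a real sequence $b$, up to a constant, by $\widehat{\nabla b}=(e^{i\theta}-1)\Phi_\rho$. Then $\|S^rb-b\|_2^2\le CD(r)$. The proof of Lemma 8 shows that the constant can be chosen so that $b_n\to0$. Take a vector $u$ of sum zero with $\|u\|_{p'}=1$. Put $\rho'_n=p'+b_nu$ for large $|n|$, and $\rho_n'=p'$ otherwise. Then $\rho'$ is tame and $\Phi_{\rho'}-\Phi_\rho\in L^2$. It is nonstationary, since nonstationarity is equivalent to $\Phi\notin L^2$. Part 2 applies. ∎

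## 5. A normal form for regular shifts

Let $\rho$ be regular and nonstationary. The sequences $f_m(n)=n^{-1/2}1_{n\ge m}$ satisfy $\|S^rf_m-f_m\|_2^2\le C\log(|r|+1)$, uniformly in $m\ge1$. Up to an $\ell^2$ error, $\rho-p$ is an absolutely summable combination of the $f_m$ and their reflections. Hence $D(r)=O(\log|r|)$, and $\rho$ is tame.

Put $\gamma_L=(\|v_L\|_p^2+\|v_{-L}\|_p^2)^{1/2}$ for $L\ge1$. This sequence has bounded variation, and $\gamma_L^2\to I=I(\rho)$. From now on we set
$$d_L=\gamma_L/\sqrt L .$$
This changes $(d_L)$ only by an $\ell^2$ sequence. Let $G_d$ be the Gaussian shift with means
$$a_n(L)=d_L\,L^{-1/2}\,1_{0\le n<L}.$$
It is a discrete form of the cone construction of log-correlated fields [BM]. We call the coordinates $(x_{n,L})_{n\in\mathbb Z}$ *channel $L$*.

**Lemma 12.** $X_\rho\cong G_d$.

*Proof.* By Theorem 2 and Lemma 7, it suffices to compare amplitudes on $(0,\pi]$. Put $m(\theta)=\lfloor\pi/\theta\rfloor$. We show that both amplitudes equal $\gamma_{m(\theta)}\sqrt{\pi/\theta}$ modulo $L^2$.

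Suppose that functions $F_m$, $m\ge1$, with values in a Hilbert space, satisfy
$$|F_m(\theta)-F_1(\theta)|\le C\sqrt m,\qquad|F_m(\theta)|\le \frac C{\theta\sqrt m}. \tag{12}$$
Use the first bound for $\theta\le\pi/m$ and the second for $\theta>\pi/m$. This shows that $F_m-1_{m\le m(\theta)}F_1$ is bounded in $L^2$, uniformly in $m$. So for every sequence $u$ of bounded variation, with $u_0=0$,
$$\sum_{m\ge1}(u_m-u_{m-1})F_m(\theta)=u_{m(\theta)}F_1(\theta)\pmod{L^2}. \tag{13}$$

First take $F_m=\sum_{n\ge m}n^{-1/2}e^{-in\theta}$. The first bound in (12) is immediate, and the second follows by Abel summation. Comparison with $\int_0^\infty t^{-1/2}e^{-it\theta}dt$ gives $F_1=e^{-i\pi/4}\sqrt{\pi/\theta}+O(1)$. Apply (13) on each half-line. Modulo $L^2$,
$$\Phi_\rho(\theta)=\sqrt{\pi/\theta}\,\big\|e^{-i\pi/4}v_{m(\theta)}+e^{i\pi/4}v_{-m(\theta)}\big\|_p=\gamma_{m(\theta)}\sqrt{\pi/\theta}.$$
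The cross term vanishes because the vectors $v_n$ are real.

The amplitude of $G_d$ is the $\ell^2$ norm of $(\gamma_Lk_L(\theta))_L$, where
$$k_L(\theta)=\frac{|\sin(L\theta/2)|}{L\sin(\theta/2)}\le\min\Big(1,\frac\pi{L\theta}\Big),\qquad\sum_Lk_L(\theta)^2=\frac{\theta(2\pi-\theta)}{8\sin^2(\theta/2)}=\frac\pi\theta+O(1).$$
The vectors $F_m=(k_L1_{L\ge m})_L$ satisfy (12). Apply (13) with $u=\gamma$. ∎

## 6. The invariant

### 6.1 Sums of Radon–Nikodym derivatives

Let $(X,\mu,T)$ be a system, and let $z$ be an independent Haar-distributed $2$-adic integer. Throughout, $N=2^j$. Put
$$\Lambda_j=\{0,\dots,N-1\}-(z\bmod N),\qquad\Omega_j=\sum_{r\in\Lambda_j}\omega_r .$$
Thus $\Omega_j\ge\Omega_0=1$. The growth exponent of $\Omega_j$ is a version of the critical dimension [Mo]. We need a finer invariance property. Write $\Delta u_j=u_j-u_{j-1}$.

**Lemma 13.**

1. *Let $\Omega'_j$ be defined from a probability $\mu'\sim\mu$. For any constants $|c_j|\le1$, the variables $\sum_{j=1}^Jc_j\,\Delta\log(\Omega_j/\Omega_j')$, $J\ge1$, are tight. In particular, $\log(\Omega_j/\Omega_j')$ is tight.*
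2. *If $\Omega_j'$ is defined from a factor of $X$, then $\Omega_j/\Omega'_j$ is tight.*

*Proof.* 1. Let $k=d(\mu+\mu')/d\mu\ge1$. The sum associated with $\mu+\mu'$ is $\Omega_jk_j/k$, where
$$k_j=\Omega_j^{-1}\sum_{r\in\Lambda_j}\omega_r\cdot k\circ T^r .$$
By symmetry between $\mu$ and $\mu'$, it suffices to show that the sums $\sum_{j\le J}c_j\Delta\log k_j$ are tight.

The finite equivalence relations $(x,z)\sim(T^rx,z+r)$, $r\in\Lambda_j$, increase with $j$. The function $k_j$ is the conditional expectation of $k$ on the sets saturated under the $j$th relation. So $k_J,k_{J-1},\dots,k_0$ is a martingale of mean $2$, with all terms at least $1$. Moreover,
$$\Big|\log k_{j-1}-\log k_j-\frac{k_{j-1}-k_j}{k_j}\Big|\le\frac12(k_{j-1}-k_j)^2 .$$
Apply Burkholder's inequalities to the square function and to the transform with multipliers $c_j/k_j$.

2. By part 1, we may give the factor the image measure of $\mu$. Then $\Omega_j'$ is the conditional expectation of $\Omega_j$ given the factor and $z$. So $\Omega_j/\Omega'_j$ has mean $1$. ∎

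### 6.2 The sums for the normal form

Now take $X=G_d$. Under $\mu_r=\mu\circ T^r$, the mean of channel $L$ is supported on $[r,r+L)$. Put
$$Z_L=L^{-1/2}\sum_{0\le n<L}x_{n,L}-d_L,\qquad M_m=\sum_{L\le m}d_LZ_L,\qquad V_m=\sum_{L\le m}d_L^2 .$$
Under $\mu$, the $Z_L$ are independent standard normals. So $M_m$ is a Brownian motion sampled at the times $V_m=(I+o(1))\log m$. Define $e_j$ and $\eta_j$ by
$$\log\Omega_j=\log N-\tfrac12V_N-M_N+e_j,\qquad\eta_j^2=\sum_Ld_L^2\min(L/N,N/L)^{1/2}. \tag{14}$$
The sequence $\eta_j$ is bounded.

**Lemma 14.**

1. *$\sup_j\mathbb E\,e_j^-<\infty$.*
2. *$\log\Omega_j/\log N\to(1-I/2)^+$ in probability. If $I>2$, then $\sum_r\omega_r<\infty$ almost surely.*
3. *If $I<2$, then $\mathbb E|e_j|\le C\eta_j$.*

The upper bounds use the size-biasing, or spine, method of [KP, LPP].

*Proof.* 1. Let $s=\min\Lambda_j$ and $Q_s=N^{-1}\sum_{s\le r<s+N}\mu_r$. Let $P_s$ be the law in which the channels $L\le N$ are centred and the channels $L>N$ are as under $\mu_s$. We have $\Omega_j=N\,(dQ_s/dP_s)(dP_s/d\mu)$. Therefore
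$$e_j=\log\frac{dQ_s}{dP_s}+u_j,$$
where $u_j$ is the log-likelihood ratio of $\mu_s$ to $\mu$ on the channels $L>N$.

Given $s$, the variable $u_j$ is normal. Its variance is $2\sum_{L>N}d_L^2|s|/L\le2\eta_j^2$, and its mean is minus half of that. So $\mathbb E|u_j|\le C\eta_j$.

Since $-s$ is uniform on $[0,N)$, shifting by $s$ shows that the first term has the law of $\log(dQ_0/dP_0)$ under $Q_0$. Its mean is the relative entropy $\mathcal K_j$ of $Q_0$ with respect to $P_0$. The mean of its negative part is at most $\mathbb E_{Q_0}(dP_0/dQ_0-1)^+$, which is the total variation distance. This proves part 1. Pinsker's inequality also gives
$$\mathbb E|e_j|\le\mathcal K_j+\sqrt{2\mathcal K_j}+C\eta_j. \tag{15}$$

2. Let $\mathcal Z=\sigma(Z_L:L\ge1)$. Under $\mu_r$, the $Z_L$ are independent normals with variance $1$ and means $-d_L\min(|r|/L,1)$. The conditional expectation $\mathbb E[\omega_r\mid\mathcal Z]$ is the corresponding likelihood ratio. Summation by parts gives, for $r\ne0$,
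$$\mathbb E[\omega_r\mid\mathcal Z]\le\exp\Big(-\sum_{m\ge|r|}\frac{|r|}{m(m+1)}M_m-\frac12V_{|r|}\Big). \tag{16}$$
The weights $|r|/(m(m+1))$ sum to $1$, and the weighted mean of $\log(m/|r|)$ is bounded.

Almost surely $M_m=o(\log m)$, so the right side of (16) is $|r|^{-I/2+o(1)}$. This gives summability for $I>2$, and the upper bound on $\log\Omega_j/\log N$ for every $I$. The lower bound follows from part 1, (14) and $\Omega_j\ge1$.

3. First let $0<I<2$. Choose $\epsilon>0$ with $I/2+2\epsilon<1$, and put
$$\Gamma_N=|M_1|+\sup_{m\ge1}\big(M_N-M_m-\epsilon|\log(m/N)|\big).$$
We have $|V_m-V_N|\le C|\log(m/N)|$. So the supremum is dominated by that of a two-sided Brownian motion with a fixed negative drift, and $\sup_N\mathbb E\Gamma_N<\infty$.

For $1\le r\le N$ we have $V_N-V_r\le(I+2\epsilon)\log(N/r)+C$. By (14) and (16),
$$\mathbb E[e^{e_j}\mid\mathcal Z]\le\frac{Ce^{\Gamma_N}}N\sum_{r=1}^N(N/r)^{I/2+2\epsilon}\le Ce^{\Gamma_N}.$$
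The term $|M_1|$ in $\Gamma_N$ accounts for $\omega_0=1$. Jensen's inequality gives $\mathbb Ee_j\le C$, and hence $\mathcal K_j\le C$. Since $I>0$, the sequence $\eta_j$ is bounded below. So (15) gives the claim.

Now let $I=0$. For $r\in[0,N)$, let $h_r\in\ell^2$ be the mean of $\mu_r$ minus the mean of $P_0$. Then $\langle h_r,h_{r'}\rangle\le K(r-r')$, where
$$K(u)=\sum_{|u|<L\le N}d_L^2+2\sum_{L>N}d_L^2\frac NL\le C+\frac12\log\frac N{|u|+1}\qquad(|u|<N).$$
Bound relative entropy by the $\chi^2$ divergence, and use $e^K-1\le Ke^K$:
$$\mathcal K_j\le\frac1{N^2}\sum_{r,r'}\big(e^{\langle h_r,h_{r'}\rangle}-1\big)\le\frac CN\sum_{|u|<N}K(u)\Big(\frac N{|u|+1}\Big)^{1/2}\le C\eta_j^2 .$$
Again (15) gives the claim. ∎

## 7. Proof of the classification

### Proof of Theorem 3

By Lemma 12, we may work with $G_d$ and $G_{d'}$. Part 1 follows from Lemma 14(2) and Hopf's criterion. For part 2, the squared $\ell^2$ distance between the means of $G_d$ and $G_{d'}$ is $\sum_L(d_L-d_L')^2$. When this is finite, the two measures are equivalent.

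For part 3, identify $G_d$ and $G_{d'}$ by an isomorphism. We then have one transformation with two equivalent measures $\mu$ and $\mu'$. Tightness means the same for both, as does convergence in probability. Lemmas 13(1) and 14(2) give $I'=I<2$. So Lemma 14(3) applies to both systems.

For $j\ge1$, put $\sigma_j^2=V_{2^j}-V_{2^{j-1}}$. Write $\vartheta_j$ for a nonnegative summable sequence that may change from line to line. Since $\gamma$ has bounded variation,
$$\big|\sigma_j-\sqrt{\log2}\;\gamma_L\big|\le\vartheta_j\qquad(2^{j-1}<L\le2^j). \tag{17}$$
In particular, $\sigma$ has bounded variation. Write $\gamma_L-\gamma_N$ as a sum of increments and apply Minkowski's inequality to the definition of $\eta_j$. This gives
$$\eta_j\le C\gamma_N+C\sum_{m\ge2}|\gamma_m-\gamma_{m-1}|\min(m/N,N/m)^{1/4}\le C\sigma_j+\vartheta_j. \tag{18}$$
The same estimates hold for the primed quantities.

Put
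$$c_j=\frac{\sigma_j-\sigma_j'}{\sigma_j+\sigma_j'}\quad(\text{with }0/0=0),\qquad\Theta_J=\sum_{j=1}^J(\sigma_j-\sigma_j')^2 .$$
Then $|c_j|\le1$, and
$$|c_{j+1}-c_j|\,(\sigma_j+\sigma_j')\le2|\sigma_{j+1}-\sigma_j|+2|\sigma'_{j+1}-\sigma'_j| .$$
By (18), $\sum_j|c_{j+1}-c_j|(\eta_j+\eta_j')<\infty$. Summation by parts and Lemma 14(3) now show that $\sum_{j\le J}c_j\Delta e_j$ is bounded in $L^1(\mu)$. Likewise, $\sum_{j\le J}c_j\Delta e'_j$ is bounded in $L^1(\mu')$.

Insert (14) into Lemma 13(1). Since $c_j(\sigma_j^2-\sigma_j'^2)=(\sigma_j-\sigma_j')^2$, the variables
$$\tfrac12\Theta_J+\sum_{j=1}^Jc_j(M_{2^j}-M_{2^{j-1}})-\sum_{j=1}^Jc_j(M'_{2^j}-M'_{2^{j-1}}) \tag{19}$$
are tight.

The first sum is a centred normal variable under $\mu$, with variance $\sum_{j\le J}c_j^2\sigma_j^2\le\Theta_J$. The second sum has the same properties under $\mu'$. If $\Theta_J\to\infty$, then (19) divided by $\Theta_J$ would converge to $1/2$ in probability. This contradicts tightness.

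Hence $\sum_j(\sigma_j-\sigma'_j)^2<\infty$. By (17),
$$\sum_L(d_L-d_L')^2=\sum_L\frac{(\gamma_L-\gamma_L')^2}L<\infty.\qquad∎$$

### Proof of Corollary 4

Here $d_L=\sqrt{I/L}$, so $X_I$ is well defined by Theorem 3(2).

1. Only $I=2$ remains. In that case $V_N=2\log N+O(1)$, so $\log\Omega_j=-M_N+e_j+O(1)$. The centred normal variable $M_N$ has variance tending to infinity, and $e_j^-$ is tight by Lemma 14(1). Thus $\sum_r\omega_r=\infty$ with probability at least $1/2$. By the Berendschot–Vaes theorem, $X_2$ is conservative. For the family (1), $I=4c^2$.

2. The product of two such shifts belongs to the same class, with limit $p\otimes p'$ and vectors $v\otimes p'+p\otimes v'$. The two summands are orthogonal for the Fisher norm, so $I$ is additive. For $k\ge1$, the $k$th power is the shift with marginals $\rho_{kn}\otimes\dots\otimes\rho_{kn+k-1}$. Its vectors are sums of $k$ orthogonal copies of $v/\sqrt k$, so $I$ is unchanged. Reflection also preserves $I$.

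3. If $J<I$, then $X_I\cong X_J\times X_{I-J}$. If $I>2$, then every system is a factor of $X_I$. Conversely, let $X_J$ be a factor of $X_I$, with $I\le2$. Then $X_J$ is conservative, so $J\le2$. Lemmas 13(2) and 14(2) give $1-I/2\le1-J/2$, that is, $J\le I$.

4. This follows from part 3 and Hopf's theorem. ∎

## References

[A] J. Aaronson, *An Introduction to Infinite Ergodic Theory*, Amer. Math. Soc., 1997.

[AIM] Y. Arano, Y. Isono, A. Marrakchi, Ergodic theory of affine isometric actions on Hilbert spaces, *Geom. Funct. Anal.* 31 (2021); arXiv:1911.04272.

[BM] E. Bacry, J.-F. Muzy, Log-infinitely divisible multifractal processes, *Comm. Math. Phys.* 236 (2003).

[BV] T. Berendschot, S. Vaes, Bernoulli actions of type III$_0$ with prescribed associated flow, arXiv:2106.02471.

[BKV] M. Björklund, Z. Kosloff, S. Vaes, Ergodicity and type of nonsingular Bernoulli actions, *Invent. Math.* 224 (2021).

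[Bu] D. L. Burkholder, Martingale transforms, *Ann. Math. Statist.* 37 (1966).

[DL] A. Danilenko, M. Lemańczyk, K-property for Maharam extensions of nonsingular Bernoulli and Markov shifts, *Ergodic Theory Dynam. Systems* 39 (2019).

[DSW] D. Denisov, A. Sakhanenko, V. Wachtel, First-passage times for random walks with nonidentically distributed increments, *Ann. Probab.* 46 (2018).

[HK] A. Hajian, S. Kakutani, Weakly wandering sets and invariant measures, *Trans. Amer. Math. Soc.* 110 (1964).

[Ha] T. Hamachi, On a Bernoulli shift with nonidentical factor measures, *Ergodic Theory Dynam. Systems* 1 (1981).

[HP] A. Holroyd, Y. Peres, Extra heads and invariant allocations, *Ann. Probab.* 33 (2005).

[KP] J.-P. Kahane, J. Peyrière, Sur certaines martingales de Benoit Mandelbrot, *Adv. Math.* 22 (1976).

[KK] Y. H. Kim, X. Kriechbaum, Absolute continuity of non-Gaussian and Gaussian multiplicative chaos measures, arXiv:2410.19979.

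[Ko] Z. Kosloff, On a type III$_1$ Bernoulli shift, *Ergodic Theory Dynam. Systems* 31 (2011).

[KS1] Z. Kosloff, T. Soo, Some factors of nonsingular Bernoulli shifts, *Studia Math.* 262 (2022); arXiv:2010.04636.

[KS2] Z. Kosloff, T. Soo, Sinai factors of nonsingular systems: Bernoulli shifts and Anosov flows, *J. Mod. Dyn.* 20 (2024), 597–634; arXiv:2111.14497. Numbering follows the arXiv version.

[Kr] U. Krengel, Transformations without finite invariant measure have finite strong generators, in *Lecture Notes in Math.* 160, Springer, 1970.

[LPP] R. Lyons, R. Pemantle, Y. Peres, Conceptual proofs of $L\log L$ criteria for mean behavior of branching processes, *Ann. Probab.* 23 (1995).

[Me] L. D. Meshalkin, A case of isomorphism of Bernoulli schemes, *Dokl. Akad. Nauk SSSR* 128 (1959).

[Mo] G. Mortiss, An invariant for non-singular isomorphism, *Ergodic Theory Dynam. Systems* 23 (2003).

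[N] M. Nussbaum, Asymptotic equivalence of density estimation and Gaussian white noise, *Ann. Statist.* 24 (1996).

[O] D. Ornstein, Bernoulli shifts with the same entropy are isomorphic, *Adv. Math.* 4 (1970).

[VW] S. Vaes, J. Wahl, Bernoulli actions of type III$_1$ and $L^2$-cohomology, *Geom. Funct. Anal.* 28 (2018).
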